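\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Integrability of Density and Kinetic Energy for $3D$ Compressible Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
A determinant inequality for positive space-time tensors with a viscous error term is derived. For the compressible Navier-Stokes equations with adiabatic exponent $\gamma$, it gives interior bounds for the density in $L^q$, $q<\gamma+1/3$, and, if $\gamma>9/8$, for the kinetic energy density in $L^s$, $s<(20\gamma+6)/(12\gamma+15)$. At $\gamma=3/2$ this means $s<12/11$. The bounds persist when a nonnegative Reynolds stress is added to the equations. In that class both exponents are optimal for $\gamma\le3/2$, and so is the threshold $9/8$. Weak solutions of the no-slip problem are constructed in every bounded domain for $\gamma>9/8$.
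\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded domain and $Q_T=\Omega\times(0,T)$. The density $\varrho\ge0$ and the velocity $\bu$ of a viscous gas in $\Omega$ are governed by the problem
\begin{subequations}\label{ns}
\begin{gather}
\partial_t(\varrho\bu)+\dv(\varrho\bu\otimes\bu)+\nabla\varrho^\gamma=\dv\mathbb S(\bu)+\varrho\mathbf f\quad\text{in }Q_T,\\
\partial_t\varrho+\dv(\varrho\bu)=0\quad\text{in }Q_T,\\
\bu=0\ \text{ on }\partial\Omega\times(0,T),\qquad(\varrho,\varrho\bu)|_{t=0}=(\varrho_0,\varrho_0\bu_0).
\end{gather}
\end{subequations}
Here $\gamma>1$, $\mathbf f\in L^\infty(Q_T)$, and $\mathbb S(\bu)=\nu_1(\nabla\bu+\nabla\bu^\top)+\nu_2\dv\bu\,\I$, with $\nu_1>0$ and $2\nu_1+3\nu_2\ge0$.

Weak solutions were constructed by Lions \cite{Li} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. For $\gamma\le3/2$ the energy inequality bounds $\varrho|\bu|^2$ only in $L^1$, so the kinetic energy of approximate solutions might concentrate. Hu \cite{Hu} obtained solutions outside a small closed set for $6/5<\gamma\le3/2$. For $\gamma=3/2$, Plotnikov \cite{Pl} excluded concentrations by bounding $\varrho|\bu|^2$ locally in $L\log^\sigma L$, $\sigma<8/21$.

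Two recent papers go much further. Hong, Peng and Zhu \cite{HPZ} bound $\varrho$ in $L^q$, $q<\gamma+1/6$, and prove existence on the torus for $\gamma>4/3$. They remark that their result extends to smooth bounded domains. Liu and Zhang \cite{LZ} prove existence in $\R^3$ for $\gamma>9/8$ by means of a projected determinant estimate. At $\gamma=3/2$, the estimates of \cite{HPZ} and \cite{LZ} imply $\varrho|\bu|^2\in L^s$ for $s<25/24$ and $s<42/41$, respectively. For inviscid flows Serre \cite{S1} had obtained the density exponent $\gamma+1/3$, but viscosity destroys the positivity on which his proof rests.

We determine how much integrability follows from the balance laws and the energy bounds. As in \cite{Pl}, the viscous stress may be any square integrable tensor. We also let the pressure be a tensor.

\begin{condition}\label{cond}
The functions $\varrho\ge0$, $\bu$, $\mathbf f$ and the symmetric matrix fields $\mathbb P\ge\varrho^\gamma\I$, $\mathbb S$ satisfy
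\[
\partial_t\varrho+\dv(\varrho\bu)=0,\qquad
\partial_t(\varrho\bu)+\dv(\varrho\bu\otimes\bu+\mathbb P)=\dv\mathbb S+\varrho\mathbf f
\]
in $\mathcal D'(Q_T)$, and
\[
\|\varrho|\bu|^2+\tr\mathbb P\|_{L^\infty(0,T;L^1(\Omega))}+\|\bu\|_{L^2(0,T;W^{1,2}(\Omega))}+\|\mathbb S\|_{L^2}+\|\mathbf f\|_{L^\infty}\le E.
\]
\end{condition}

This covers, uniformly in $\varepsilon$, the regularized problems of \cite{Pl}, in which $\mathbb P=\varrho^\gamma(1+\varepsilon\varrho^m)\I$. We denote by $p\ge\varrho^\gamma$ the least eigenvalue of $\mathbb P$, and set
\[
s(\gamma)=\frac{20\gamma+6}{12\gamma+15}=1+\frac{8\gamma-9}{12\gamma+15},\qquad s(3/2)=\frac{12}{11}.
\]

\begin{theorem}\label{main}
Let $\gamma>1$, let Condition \ref{cond} hold, and let $K\subset Q_T$ be compact. Then
\begin{equation}\label{dens}
\int_K(\varrho^{1/3}p)^\theta\,dxdt\le c\quad\text{for }0<\theta<1.
\end{equation}
In particular, $\|\varrho\|_{L^q(K)}\le c$ for $1\le q<\gamma+1/3$. If $\gamma>9/8$, then
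\begin{equation}\label{kin}
\int_K(\varrho|\bu|^2)^s\,dxdt\le c\quad\text{for }1\le s<s(\gamma).
\end{equation}
The constants depend only on $E$, $K$, $Q_T$, $\gamma$ and the exponents.
\end{theorem}

Neither exponent can be raised.

\begin{theorem}\label{sharp}
Let $1<\gamma\le3/2$, and let $q>\gamma+1/3$, respectively $s>\max\{1,s(\gamma)\}$. There is a sequence satisfying Condition \ref{cond} with fixed $Q_T$ and $E$, with $\mathbf f=0$ and $\mathbb S=\mathbb S(\bu)$, along which $\|\varrho\|_{L^q(K)}\to\infty$, respectively $\|\varrho|\bu|^2\|_{L^s(K)}\to\infty$, for a fixed compact set $K\subset Q_T$.
\end{theorem}

Thus Condition \ref{cond} implies a local $L^s$ bound for the kinetic energy density with some $s>1$ if and only if $\gamma>9/8$. Since our estimates are local, they also carry the existence range of \cite{LZ} over to the boundary value problem.

\begin{theorem}\label{exist}
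Let $\gamma>9/8$, let $\Omega$ be any bounded domain, and let $0\le\varrho_0\in L^\gamma(\Omega)$, $\varrho_0|\bu_0|^2\in L^1(\Omega)$. Then problem \eqref{ns} has a renormalized weak solution with $\bu\in L^2(0,T;W^{1,2}_0(\Omega))$ such that, for almost every $t$,
\begin{equation}\label{energy}
\Big[\int_\Omega\Big(\frac{\varrho|\bu|^2}2+\frac{\varrho^\gamma}{\gamma-1}\Big)dx\Big]_0^t+\int_0^t\!\!\int_\Omega\mathbb S(\bu):\nabla\bu\le\int_0^t\!\!\int_\Omega\varrho\mathbf f\cdot\bu.
\end{equation}
\end{theorem}

Here the momentum equation, with its initial datum, is tested against $C_0^\infty(\Omega\times[0,T))$. With $\varrho,\bu$ extended by zero, the continuity equation and the equations
\begin{equation}\label{renorm}
\partial_tb(\varrho)+\dv(b(\varrho)\bu)=(b(\varrho)-\varrho b'(\varrho))\dv\bu,
\end{equation}
with their initial data, are tested against $C_0^\infty(\R^3\times[0,T))$. The function $b\in C^1[0,\infty)$ is any function which is constant near infinity.

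We do not settle the solvability of \eqref{ns} for $1<\gamma\le9/8$, nor the endpoint exponents in Theorem \ref{main}. The examples of Theorem \ref{sharp} contain a Reynolds stress $\mathbb P-\varrho^\gamma\I\ge0$, so they are not solutions of \eqref{ns}. They show that a proof of better exponents has to use more than Condition \ref{cond}.

Our starting point is Serre's use of optimal transport \cite{S1}. The Hessian of a transport potential need not be square integrable. We therefore truncate it and repeat the construction in small ellipsoids, with a small loss at each generation. This way of counting losses is familiar from induction on scales, see \cite{Gu}. The truncation uses the logarithmic Laplace transform, as in convex geometry \cite{Kl,BE}. For the kinetic energy we add a fictitious mass at rest. The completion of a tensor by auxiliary terms appears, for hard spheres, in \cite{S2}.

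\section{Localization. Auxiliary inequality}\label{loc}

Write $z=(z_0,\dots,z_3)=(t,x)$. Let $\Dv$ be the row-wise divergence in $z$, let $B_R$ be the ball $|z|<R$, and put $\Pi=\operatorname{diag}(0,1,1,1)$. A $3\times3$ matrix is identified with a $4\times4$ matrix whose row and column of index $0$ vanish. All our estimates come from the following inequality.

\begin{proposition}\label{det}
Let $\A=(A_{ij})\ge0$ be a symmetric $4\times4$ matrix field on $B_4$ such that, for a constant $b$,
\begin{equation}\label{struct}
A_{00}\Pi\le b\,\A,\qquad\Dv\A=\Dv\mathbb T+\mathbf F,\qquad\mathbb T=\Pi\mathbb T\Pi.
\end{equation}
Then, for $1\le q<4/3$,
\[
\|(\det\A)^{1/4}\|_{L^q(B_1)}\le C(q,b)\big(\|\A\|_{L^1(B_4)}+\|\mathbf F\|_{L^1(B_4)}+\|\mathbb T\|_{L^2(B_4)}\big).
\]
\end{proposition}

By dilation, $B_1$ and $B_4$ may be replaced by $B_R$ and $B_{4R}$. The proof is given in Section \ref{secdet}.

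Assume Condition \ref{cond}. Fix $\lambda\in C_0^\infty(Q_T)$ with $0\le\lambda\le1$ and $\lambda=1$ on $K$. With $\mathbf U=(1,\bu)$, set
\begin{gather*}
\A=\lambda(\varrho\mathbf U\otimes\mathbf U+\mathbb P+\Pi),\qquad\mathbb T=\lambda\mathbb S,\\
\mathbf F=(\varrho\mathbf U\otimes\mathbf U+\mathbb P+\Pi-\mathbb S)\nabla_z\lambda+\lambda\varrho\,(0,\mathbf f),
\end{gather*}
and extend these fields by zero to $\R^4$. Since $\A\ge\lambda(1+\varrho^\gamma)\Pi\ge\lambda\varrho\Pi$, relations \eqref{struct} hold with $b=1$. Moreover,
\begin{equation}\label{bounds}
\|\A\|_{L^1}+\|\mathbf F\|_{L^1}+\|\mathbb T\|_{L^2}+\|F_0\|_{L^\infty(\R;L^{2\gamma/(\gamma+1)}(\R^3))}\le c.
\end{equation}
As $\det\A\ge\lambda^4\varrho p^3$, Proposition \ref{det} yields \eqref{dens}.

\section{The determinant inequality}\label{secdet}

For a positive matrix $G$ write $|\xi|_G=(G\xi\cdot\xi)^{1/2}$. The test functions are supplied by the next lemma, which is proved in the Appendix.

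\begin{lemma}\label{transport}
There are absolute constants $C$, $N_0$ and $c_0\in(0,1)$ with the following property. Let $\mu$ be a probability density on $B_4$ and $N\ge N_0$. Then there are an open set $U\subset B_2$, a continuous function $\delta:U\to(0,1]$, a continuous symmetric matrix field $h$ on $U$, and functions $\varphi_n\in W^{2,\infty}$ compactly supported in $B_4$, such that, with $g=h/\delta$:
\begin{itemize}
\item[(a)] $|U|\le C/N$, and $\mu\le N$ almost everywhere in $B_2\setminus U$. On $U$ we have $\I\le h\le CN^2\I$ and $\delta h\le2\I$.
\item[(b)] For $z\in U\cap B_1$, the ellipsoid $O(z)=\{z':|z'-z|_{g(z)}\le c_0\}$ lies in $U$. On it, $g$ and $\delta$ are within a factor $2$ of $g(z)$ and $\delta(z)$, and
\[
\int_{O(z)}\mu\le C\delta(z)^4(\det g(z))^{1/2}.
\]
\item[(c)] $|\nabla\varphi_n|+|D^2\varphi_n|\le CN^2$ and $D^2\varphi_n\ge\frac12h_n-C\log N\,\I$ in $B_4$, where $h_n\ge0$ and $h_n\to h$ pointwise in $U$.
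\end{itemize}
\end{lemma}

We prove Proposition \ref{det} in four steps. Normalize the sum of the three norms on its right hand side to $1$. It suffices to show that for every $\epsilon\in(0,1/4)$ and every set $Z\subset B_1$ of positive measure,
\begin{equation}\label{weak}
\int_Z(\det\A)^{1/4}\,dz\le C_\epsilon|Z|^{1/4-\epsilon}.
\end{equation}
Indeed, applied to superlevel sets, this is a weak $L^{4/(3+4\epsilon)}$ bound.

Fix $Z$, put $\mu=1+|Z|^{-1}\mathbf 1_Z$ on $B_4$, and write $\mu(X)=\int_X\mu$. Let $N$ be large and $L=C_1\log N$, with $C_1$ large. In this section $C$ and $C_1$ depend only on $b$.

\paragraph{Step 1. Cells.}
A cell $S$ consists of a point $z_S$, a positive matrix $G$ and a number $w>0$. We put $H=wG$. The \emph{core} of $S$ is $\{|z-z_S|_G<1\}$, and its \emph{hull} is $\widehat S=\{|z-z_S|_G<4\}$. Note that
\begin{equation}\label{vol}
|\widehat S|\det H=|B_4|\,w^4(\det G)^{1/2}.
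\end{equation}
We construct countable families $\mathcal F_j$ of cells whose hulls lie in $B_4$ and overlap at most $L^j$ times, and which satisfy
\begin{equation}\label{inv}
H\ge\I,\quad(\tr\Pi H)^2\le9\det H,\quad w^2G\le L^j\I,\quad\mu(\widehat S)\le L^{j+1}|\widehat S|\det H.
\end{equation}
The family $\mathcal F_0$ consists of the single cell $z_S=0$, $G=\I$, $w=1$.

Let $S\in\mathcal F_j$ and $y=G^{1/2}(z-z_S)$. Call $S$ \emph{active} if
\begin{equation}\label{active}
\mu(\widehat S)>N^{-4}|\widehat S|\det H,
\end{equation}
and \emph{passive} otherwise. If $S$ is active, apply Lemma \ref{transport}, in the variable $y$, to the normalized restriction of $\mu$ to $\widehat S$, and set
\[
U_S=\{z:y\in U\},\qquad w'(z)=w\delta(y),\qquad G_1(z)=G^{1/2}g(y)G^{1/2}.
\]
If $S$ is passive, set
\[
U_S=\{z:|y|<2\},\qquad w'=w/N,\qquad G_1=G+\I/w'.
\]
In both cases put $H_1=w'G_1$. Then $H_1\ge\I$ and $w'^2G_1\le2w^2G$. With $M=(8/c_0)^2$, define
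\[
G'=M\big(G_1+(\tr\Pi G_1)\,e_0\otimes e_0\big),\qquad H'=w'G'.
\]

We use the standard covering for slowly varying metrics. In the intersection of $U_S$ with the core of $S$, choose a maximal set of points $z_\alpha$ for which the ellipsoids $\{|z-z_\alpha|_{G'(z_\alpha)}<1/4\}$ are disjoint. The cells $S'=(z_\alpha,G'(z_\alpha),w'(z_\alpha))$ are the \emph{children} of $S$, and $\mathcal F_{j+1}$ consists of all children of cells of $\mathcal F_j$.

By Lemma \ref{transport}(b), or trivially if $S$ is passive, the hull of a child lies in $U_S$, and on it $G'$ and $w'$ are within a factor $2$ of their values at the centre. Thus, whenever two such hulls meet, their matrices are within a factor $4$ of each other. By maximality, the cores of the children cover the part of $U_S$ lying in the core of $S$. By comparison of volumes, their hulls overlap at most $C$ times.

Let us verify \eqref{inv} for a child. The first and third relations are clear. The spatial block of $H_1$ has eigenvalues at least $1$, so its determinant is at least $\frac13\tr\Pi H_1$. Hence $\det H'\ge\frac13M^4(\tr\Pi H_1)^2$, which gives the second relation. For the fourth we use \eqref{vol} and $G'\ge G_1$. If $S$ is active, then
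\[
|\widehat S'|\det H'\ge\delta^4(\det g)^{1/2}|\widehat S|\det H,\qquad
\mu(\widehat S')\le C\delta^4(\det g)^{1/2}\mu(\widehat S).
\]
If $S$ is passive, then $|\widehat S'|\det H'\ge N^{-4}|\widehat S|\det H\ge\mu(\widehat S')$.

\paragraph{Step 2. Decay of the volume.}
For an active cell, $\sum|\widehat S'|\le C|\widehat S|/N$ and $\|H'\|\le CN^2\|H\|$. For a passive cell, $\mu\ge1$ implies $\det H\ge N^4$. Hence $\|H\|\ge N$ and $\|H'\|\le C\|H\|/N$. In both cases
\[
\sum_{S'}|\widehat S'|\,\|H'\|^{1/4}\le CN^{-1/4}|\widehat S|\,\|H\|^{1/4}.
\]
For large $N$ it follows that
\begin{equation}\label{decay}
\sum_{S\in\mathcal F_j}|\widehat S|\le|B_4|\,N^{-j/8}.
\end{equation}

\paragraph{Step 3. Estimate of the stress.}
Set $a(S)=\int_{\widehat S}H:\A$ and $a_j=\sum_{S\in\mathcal F_j}a(S)$. The first relation in \eqref{struct} gives $(\tr\Pi H_1)A_{00}\le b\,H_1:\A$. Therefore
\[
\sum_{S'}a(S')\le C\int_{U_S}H_1:\A.
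\]
If $S$ is passive, then $H_1\le2H$, and the right hand side is at most $Ca(S)$.

If $S$ is active, put $\phi_n(z)=w\varphi_n(y)$. By \eqref{struct} and mollification of the test function,
\[
\int\A:D^2\phi_n=\int\mathbb T:D^2\phi_n-\int\mathbf F\cdot\nabla\phi_n.
\]
We have $|\nabla\phi_n|\le CN^2L^{j/2}$ and $\pm D^2\phi_n\le CN^2H$. Only the spatial block of $D^2\phi_n$ is paired with $\mathbb T$. Lemma \ref{transport}(c) and Fatou's lemma give
\[
\int_{U_S}H_1:\A\le C\log N\,a(S)+CN^2\Big(L^{j/2}\|\mathbf F\|_{L^1(\widehat S)}+(\tr\Pi H)|\widehat S|^{1/2}\|\mathbb T\|_{L^2(\widehat S)}\Big).
\]
The key observation is that \eqref{inv} and \eqref{active} imply
\[
(\tr\Pi H)|\widehat S|^{1/2}\le3N^2\mu(\widehat S)^{1/2}.
\]
Sum over $\mathcal F_j$, using the Cauchy inequality, the bound on the overlap, and $\mu(B_4)\le C$. We get $a_{j+1}\le La_j+CN^4L^{2j}$, and hence
\begin{equation}\label{stress}
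a_j\le CN^4L^{2j}.
\end{equation}

\paragraph{Step 4. End of the proof.}
Let $J$ be the least integer with $|B_4|N^{-J/8}\le|Z|/2$, and let $Z'$ be the part of $Z$ covered by the cores of $\mathcal F_J$. By \eqref{decay}, $|Z'|\le|Z|/2$.

Every point of $Z\setminus Z'$ lies, for some $j<J$, in the core of a cell $S\in\mathcal F_j$ but in no core of its children. This cell is active, and the point is outside $U_S$. For almost every such point, Lemma \ref{transport}(a) and \eqref{inv} give
\[
|Z|^{-1}\le CN\mu(\widehat S)/|\widehat S|\le CNL^J\det H.
\]
Since $4(\det H\det\A)^{1/4}\le H:\A$, estimate \eqref{stress} yields
\[
\int_{Z\setminus Z'}(\det\A)^{1/4}\le C(NL^J|Z|)^{1/4}\sum_{j<J}a_j\le CN^5L^{3J}|Z|^{1/4}.
\]
Fix $N$ so large that $24\log L\le\epsilon\log N$. Then the right hand side is at most $C_\epsilon|Z|^{1/4-\epsilon}$. Repeat the argument with $Z'$ in place of $Z$, and so on. Summing a geometric series, we obtain \eqref{weak}. Proposition \ref{det} is proved.

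\section{Estimates of local averages}\label{aver}

We return to the setting of Section \ref{loc}. Let $\omega(x)=e^{-|x|}/(8\pi)$ and $\omega_r=r^{-3}\omega(\cdot/r)$, $0<r\le1$. With convolution taken in $x$, put
\[
\varrho_r=\omega_r*(\lambda\varrho),\qquad p_r=\omega_r*(\lambda\varrho^\gamma),\qquad e_r=\omega_r*(\lambda\varrho|\bu|^2).
\]
These functions are bounded by $cr^{-3}$, and $\varrho_r^\gamma\le p_r$ by Jensen's inequality.

\begin{proposition}\label{avp}
For every $\gamma>1$ and $\epsilon>0$,
\begin{equation}\label{J}
J:=\int_{\R^4}\varrho_r^{\gamma/3+1/4}\,p_r^{2/3}\,e_r^{1/3}\,dxdt\le c\,r^{-3/4-\epsilon}.
\end{equation}
Moreover,
\begin{equation}\label{mom}
\|\lambda\varrho\bu\|_{L^2(\R;H^{-\sigma}(\R^3))}\le c\quad\text{for }\sigma>\frac{11}{8\gamma+2}.
\end{equation}
\end{proposition}

For flows in $\R^3$ with $\gamma>9/8$, a momentum bound of this kind is proved in \cite{LZ} under the further restriction $\sigma>11/12$.

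\begin{proof}
The integral $J$ is finite, and we may assume $J\ge r^{-3/4}$. Introduce the fictitious density
\[
\varrho_*=\kappa\varrho_r^{\gamma+3/4},\qquad\kappa=r^{3/2}/J\le r^{9/4}.
\]
Then $\varrho_*\le cp_r$. Since $|\nabla\omega_r|\le\omega_r/r$, the mass balance and the Cauchy inequality give
\[
|\partial_t\varrho_r|\le r^{-1}(\varrho_re_r)^{1/2}+\omega_r*|F_0|.
\]
We have $\int\varrho_r^{\gamma+1/4}e_r^{1/2}\le cr^{-1/2}J$. Also $\varrho_r\le cr^{-3/\gamma}$, so that for almost every $t$,
\[
\|\varrho_r^{\gamma-1/4}\|_{L^{2\gamma/(\gamma-1)}}\le\|\varrho_r\|_{L^\infty}^{\gamma/2+1/4}\|\varrho_r\|_{L^\gamma}^{(\gamma-1)/2}\le cr^{-3/2-3/(4\gamma)}\le cr^{-9/4}.
\]
In view of \eqref{bounds},
\[
\|\partial_t\varrho_*\|_{L^1(\R^4)}\le c\kappa\,(r^{-3/2}J+r^{-9/4})\le c.
\]
Next, $\omega_r*\A\ge\max\{\varrho_r,p_r\}\Pi$. Consequently the tensor
\[
\A_*=\omega_r*\A+\varrho_*\,e_0\otimes e_0
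\]
satisfies the hypotheses of Proposition \ref{det}, with $b$ and all three norms bounded by $c$. Its spatial block dominates the sum of $p_r\I$ and a nonnegative matrix of trace $e_r$. Hence $\det\A_*\ge\varrho_*p_r^2e_r$.

Put $f=(\varrho_*p_r^2e_r)^{1/3}\le cr^{-4}$. Let $B_R$ contain the unit neighbourhood of the support of $\lambda$. For $0<\epsilon<1/4$, Proposition \ref{det} gives
\[
\int_{B_R}f\le cr^{-4\epsilon}\int_{B_R}f^{1-\epsilon}\le cr^{-4\epsilon}.
\]
Outside $B_R$ we have $\varrho_*\le c$, so $f\le c(p_r+e_r)$ there. Thus $r^{1/2}J^{2/3}=\int f\le cr^{-4\epsilon}$. As $\epsilon$ is arbitrary, this proves \eqref{J}.

From \eqref{J} we get $\int\varrho_r^{\gamma+1/4}e_r\le cr^{-11/4-\epsilon}$. H\"older's inequality for the measure $e_r\,dxdt$ gives
\[
\|\omega_r*(\lambda\varrho\bu)\|_{L^2(\R^4)}^2\le\int\varrho_re_r\le cr^{-11/(4\gamma+1)-\epsilon}.
\]
By Plancherel's theorem, $\|g\|_{H^{-\sigma}}^2\le c\int_0^1\|\omega_r*g\|_{L^2}^2r^{2\sigma-1}dr$, and \eqref{mom} follows.
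\end{proof}

\section{Proof of Theorem \ref{main}}

Only \eqref{kin} is left to prove. Let $v=\lambda|\bu|$ and $N(t)=\|\nabla v(t)\|_{L^2(\R^3)}$, so that $\int N^2dt\le c$. We first cover the set of large velocities.

\begin{lemma}\label{cover}
Let $\beta>1$ and $V>0$. Up to a null set, $\{x:v(x,t)>V\}$ is covered by disjoint dyadic cubes with sides $r_i\le1$ such that $\sum_i(V^2r_i)^\beta\le cN(t)^{2\beta}$.
\end{lemma}

\begin{proof}
We may assume $0<N<\infty$. Let $R$ be the least power of $2$ with $R\ge CN^2/V^2$, where $C$ is large. If $R>1$, take the unit cubes meeting $\Omega$.

Otherwise, by Sobolev's inequality, the mean of $v$ over any cube of side $R$ is at most $V/2$. The means over a dyadic cube $Q$ of side $r$ and over any of its eight dyadic subcubes differ by at most $cr^{-1/2}\|\nabla v\|_{L^2(Q)}$. By telescoping, each Lebesgue point with $v>V$ lies in a dyadic cube $Q$ of side $r\le R$ such that
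\[
V^2(r/R)^{\beta-1}\le c\,r^{-1}\int_Q|\nabla v|^2.
\]
For such a cube, $(V^2r)^\beta\le cN^{2\beta-2}\int_Q|\nabla v|^2$. Now sum over the maximal cubes with this property.
\end{proof}

Note that $s(\gamma)<\min\{\gamma,5/3\}$. The set $\{|\bu|\le1\}$ therefore contributes a bounded amount to \eqref{kin}. So does the set $\{\varrho\le1\}$, because on its sections in $K$
\[
\int(\varrho|\bu|^2)^{5/3}dx\le\Big(\int\varrho|\bu|^2dx\Big)^{2/3}\|v\|_{L^6}^2\le cN^2.
\]
It remains to consider, for $D,V\in\{1,2,4,\dots\}$, the sets
\[
Z(t)=\{x:(x,t)\in K,\ D<\varrho\le2D,\ V<|\bu|\le2V\}.
\]
Put $\Lambda=DV^2$ and $\mathcal E(t)=\Lambda|Z(t)|$. Then $\mathcal E\le E$. Fix a small $\epsilon>0$ and set
\[
X(t)=\sum_{r=1,1/2,1/4,\dots}r^{3/4+\epsilon}\int_{\R^3}\varrho_r^{\gamma/3+1/4}p_r^{2/3}e_r^{1/3}\,dx.
\]
By \eqref{J}, $\int X\,dt\le c$. Introduce the exponents
\[
\alpha=\frac{8\gamma-9}{12}-\frac\epsilon3,\qquad a=\frac{\gamma+4+\epsilon}3,\qquad d=\gamma+\frac14,\qquad\beta=\frac d{a-1}>1.
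\]

Fix $t$, take the cubes $Q_i$ of Lemma \ref{cover}, and put $\mathcal E_i=\Lambda|Z\cap Q_i|$. On $Q_i$, with $r=r_i$,
\[
\mathcal E_ir^{-3}\le ce_r,\qquad V^{-2}\mathcal E_ir^{-3}\le c\varrho_r,\qquad D^{\gamma-1}V^{-2}\mathcal E_ir^{-3}\le cp_r.
\]
Insert these bounds into $X$, and use first $D=\Lambda V^{-2}$ and then $r_i^3\ge\mathcal E_i/\Lambda$:
\[
cX\ge\Lambda^{2(\gamma-1)/3}\sum_i\mathcal E_i^{\gamma/3+5/4}r_i^{1/4+\epsilon}(V^2r_i)^{-d}\ge\Lambda^\alpha\sum_i\mathcal E_i^a(V^2r_i)^{-d}.
\]
By H\"older's inequality and Lemma \ref{cover},
\[
\mathcal E^a\le\Big(\sum_i\mathcal E_i^a(V^2r_i)^{-d}\Big)\Big(\sum_i(V^2r_i)^\beta\Big)^{a-1}\le c\Lambda^{-\alpha}XN^{2d}.
\]
Since $a<d+1$ and $\mathcal E\le E$, it follows that
\[
\mathcal E\le c\,\mathcal E^{a/(d+1)}\le c\Lambda^{-\alpha/(d+1)}(X+N^2).
\]
Therefore
\[
\int_0^T\!\!\int_{Z(t)}(\varrho|\bu|^2)^s\,dxdt\le c\,(DV^2)^{s-1-\alpha/(d+1)}.
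\]
As $\epsilon\to0$, the ratio $\alpha/(d+1)$ tends to $s(\gamma)-1$. For $s<s(\gamma)$ and small $\epsilon$, the sum over $D$ and $V$ converges. Theorem \ref{main} is proved.

\section{Proof of Theorem \ref{sharp}}

We arrange small clouds of gas in a self-similar hierarchy. The clouds of one level store the impulse of a weak stress and release it as a short pulse of a strong stress, which drives the next level. The first two steps describe the motion, and the last three supply the stress and the estimates.

\paragraph{Step 1. Bars.}
For a segment $\ell$ with unit direction $\mathbf e$, let $\mathbb S_\ell=\mathbf e\otimes\mathbf e\,\mathcal H^1|_\ell$. We call $f\mathbb S_\ell$, $f\ge0$, a \emph{bar} of strength $f$. The force $-\dv(f\mathbb S_\ell)$ pushes the endpoints of $\ell$ apart with magnitude $f$. A \emph{bar system} is a sum or an integral of bars, and its strength is the sum or the integral of their strengths. The \emph{cross} $\mathbb C(x,R)$ is the sum of the three bars of unit strength on the segments $[x-Re_i,x+Re_i]$.

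\begin{lemma}\label{bars}
There is an absolute constant $c_*\in(0,1)$ such that, for every bar system $\mathbb Q$ of strength at most $c_*$ lying in $B(x,c_*R)$, there is a matrix measure $\mathbb M\ge0$ supported in $\overline B(x,R)$ with $\dv(\mathbb Q+\mathbb M)=\dv\mathbb C(x,R)$.
\end{lemma}

\begin{proof}
By averaging, it suffices to treat one bar. Consider two arms of a cross, and use coordinates $y$ in their plane. In the disc $|y|<R$ their sum is $\cof D^2\Phi_0$, where $\Phi_0=(|y_1|+|y_2|)/2$. Let $\mathcal L$ be a line in this plane which meets the disc $|y|<R/8$, and put
\[
\Phi=\max\{\Phi_0,\ (R+\dist(y,\mathcal L))/8\}.
\]
This function is convex. It equals $\Phi_0$ for $|y|\ge R/2$, and equals the second expression for $|y|\le R/8$. The measure $\cof D^2(\Phi-\Phi_0)$ is divergence free and compactly supported. Adding it to the two arms, we obtain a nonnegative measure which contains a bar of strength $1/4$ on $\mathcal L\cap\{|y|<R/8\}$.

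Apply this operation to fixed fractions of the arms. It allows us to translate a cross slightly along one of its axes, or to rotate it about one of its axes. The cost is an absolute factor in size and strength, and the remainder is nonnegative. Three translations and two rotations place an arm on the prescribed segment.
\end{proof}

Testing the identity of the lemma with the field $x\mapsto x$ shows that $\int\tr(\mathbb Q+\mathbb M)=6R$.

\paragraph{Step 2. The hierarchy.}
Let $n$ be a large even integer, and let $M,V,\tau,b$ be positive numbers. Put $\sigma=V\tau$ and $F=MV/\tau$. At level $j$, the units of mass, velocity, time, length and force will be $M^j$, $V^j$, $\tau^j$, $\sigma^j$ and $F^j$. We assume that
\begin{equation}\label{par1}
n\sigma,\quad n^3\tau,\quad n^3M,\quad n^2MV\quad\text{are below a small absolute constant},
\end{equation}
and that
\begin{equation}\label{par2}
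\begin{gathered}
b\le\sigma,\qquad b^3<M,\qquad MV^2<1,\qquad n^3\tau V^2b<1,\\
(M/b^3)^\gamma<F/b^2,\qquad V/b<F/b^2.
\end{gathered}
\end{equation}
Let $\chi$ be the standard radial mollifier, positive on the open unit ball. A \emph{cloud} of mass $m$, centre $X(t)$ and radius $\beta(t)$ has density $m\chi_\beta(x-X)$ and velocity $\dot X+(\dot\beta/\beta)(x-X)$. It consists of the particles $X+\beta\eta$, with $\eta$ distributed according to $\chi$.

A \emph{node} of level $j$ has a centre, a time interval of length $\tau^j$, and a \emph{pulse interval} of length $\tau^{j+1}$ in the middle fifth of its time interval. At both ends of its time interval, it consists of one cloud of mass $M^j$ and radius $b^j$, at rest at the centre. We describe the motion in between in the units of level $j$, with centre $0$ and time interval $[0,1]$.

Consider the grid of the $n^3$ points with coordinates in $\{\pm\frac1n,\pm\frac3n,\dots,\pm\frac{n-1}n\}$, and its $3n^2$ rows parallel to the axes. Divide the mass into $n^3$ \emph{cargo} clouds of mass $M$, $6n^2$ \emph{buffer} clouds of mass $1/(12n^2)$, and a remainder which stays at $0$. The motion is smooth and has the following phases.
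\begin{itemize}
\item For $0\le t\le1/6$, all centres are at $0$, and the common radius decreases from $(b/\sigma)^j$ to $b(b/\sigma)^j$, with $|\dot\beta|+|\ddot\beta|\le C$.
\item For $1/6\le t\le1/3$, each centre moves to its station $X^*$ by the law $X=\zeta(t)X^*$, where $\zeta$ is a fixed function increasing from $0$ to $1$. The cargo stations are the grid points. Each row carries two buffer stations, with coordinates $\pm3$ along the row.
\item For $1/3\le t\le2/3$, only the buffers move, and their coordinates along the rows are $\pm\xi(t)$. Here $\xi=3$ near the ends of this phase, $2\le\xi\le4$, $|\dot\xi|\le C$, $-C\le\ddot\xi\le C/\tau$, and $\ddot\xi\ge1/\tau$ on the pulse interval. Such a function is obtained by smoothing a corner.
\item For $2/3\le t\le1$, the first two phases are reversed.
\end{itemize}

During the pulse interval, each cargo cloud is at rest and has mass $M^{j+1}$ and radius $b^{j+1}$ in the original units. We let it perform the motion of a node of level $j+1$, called a child. By \eqref{par1}, we can give the $n^3$ children disjoint pulse intervals.

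Start from one node of level $0$, with centre $0$ and time interval $[1,2]$. Its cloud is at rest at all other times. Stop at level $J$, whose nodes have no children.

At any time at most $n^3$ nodes of each level are present. The times at which level $j$ is present have measure between $n^{-3}(n^3\tau)^j$ and $(n^3\tau)^j$. Since $n\sigma$ is small and $b\le\sigma$, clouds belonging to different nodes are disjoint.

\paragraph{Step 3. The stress.}
Within a node, particles are accelerated in pairs, by opposite forces along the segment joining them. The pairs are $\pm\beta\eta$ in the first phase, $\pm X+\beta\eta$ in the second, and corresponding particles of the two buffers of a row in the third. Thus the required force is $-\dv(\mathbb Q^+-\mathbb Q^-)$, where $\mathbb Q^\pm$ are bar systems. In the units of the node, the strength of $\mathbb Q^-$ is bounded by an absolute constant.

To absorb the pressure, we introduce a further bar system
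\[
\mathbb H=n^{-3}\sum_{\text{clouds}}\mathbb C(X,\beta)*\chi_{3\beta}.
\]
Its strength is also bounded by an absolute constant, and $\mathbb H\ge C^{-1}n^{-3}\beta^{-2}\I$ on each cloud. All these bars lie in $B(0,10)$.

Let $\mathbb G$ be the cross $A\,\mathbb C(0,11/c_*)$ convolved with $\chi_{(b/\sigma)^j}$, where $A$ is a large absolute constant. Applying Lemma \ref{bars} to each translate of the cross and averaging, we find a measure $\mathbb M\ge0$ with $\dv(\mathbb M+\mathbb Q^-+\mathbb H)=\dv\mathbb G$. Hence replacing $\mathbb G$ by $\mathbb M+\mathbb Q^++\mathbb H$ produces exactly the required force.

During the pulse, $\mathbb Q^+$ contains along each row a bar of strength at least $1/(12n^2\tau)$, convolved with the profile of the clouds. By \eqref{par1}, this strength exceeds $AF$, and the crosses of different children do not overlap. Therefore $\mathbb Q^+$ dominates the sum of the tensors $\mathbb G$ of all children, and the replacement can be repeated at the next level. At level $0$ we start from the time independent, divergence free tensor obtained by prolonging the arms of $\mathbb G$ to full lines.

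Let $\mathbb B\ge0$ be the resulting stress. Take for $\Omega$ a large ball, and let $T=3$. Let $\varrho_a$, $\bu_a$ be the densities and velocities of the clouds. Add a background of unit density at rest, and set
\[
\varrho=1+\sum_a\varrho_a,\qquad\varrho\bu=\sum_a\varrho_a\bu_a,\qquad\mathbb K=\sum_a\varrho_a\bu_a\otimes\bu_a\ge\varrho\bu\otimes\bu.
\]
Then $\varrho$ and $\bu$ are smooth, $\bu$ is supported in a fixed compact set, and
\[
\partial_t\varrho+\dv(\varrho\bu)=0,\qquad\partial_t(\varrho\bu)+\dv(\mathbb K+\mathbb B)=0.
\]

\paragraph{Step 4. Verification of Condition \ref{cond}.}
In this step $c$ may depend on the parameters, but not on $J$. At each time,
\[
\int_\Omega\tr(\mathbb K+\mathbb B)\le c\sum_j(MV^2)^j\le c.
\]
For every $\vartheta\in(0,1)$ we have $|\nabla\chi|\le c\chi^{1-\vartheta}$. Since $\varrho\ge\max\{1,\varrho_a\}$, on the clouds of level $j$
\[
\varrho\le c(M/b^3)^j,\qquad|\nabla\bu|\le c(Vb^{-1-3\vartheta})^j,\qquad\mathbb B\ge c^{-1}(F/b^2)^j\I.
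\]
Take $\vartheta$ small. By \eqref{par2},
\[
\int_{Q_T}|\nabla\bu|^2\le c\sum_j(n^3\tau V^2b^{1-6\vartheta})^j\le c.
\]
The second line of \eqref{par2} shows that, after adding to $\mathbb B$ a constant multiple of $\I$ independent of $J$, we have $\mathbb B\ge(\varrho^\gamma+|\mathbb S(\bu)|+1)\I$. Hence
\[
\mathbb P=\mathbb K-\varrho\bu\otimes\bu+\mathbb B+\mathbb S(\bu)
\]
has all the required properties, except that $\mathbb B$ may be a measure. To remove this defect, mollify $\varrho$, $\varrho\bu$, $\mathbb K$, $\mathbb B$ in $x$ at a very small scale depending on $J$. The equations and the inequality $\mathbb K\ge\varrho\bu\otimes\bu$ persist, while $\varrho$ and $\bu$ change arbitrarily little in $C^1$.

During a fixed part of the second phase, the buffers of level $J$ are disjoint from all other clouds and have speed at least $V^J/c$. Consequently, for a fixed compact set $K$,
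\begin{equation}\label{lower}
c\int_K\varrho^q\ge\Big(n^3\tau b^3\Big(\frac M{b^3}\Big)^q\Big)^J,\qquad
c\int_K(\varrho|\bu|^2)^s\ge\Big(n^3\tau b^3\Big(\frac{MV^2}{b^3}\Big)^s\Big)^J.
\end{equation}

\paragraph{Step 5. Choice of the parameters.}
For the kinetic energy, let $k_0=\max\{0,(8\gamma-9)/(3\gamma-1)\}\le6/7$. Take $k\in(k_0,1)$ and
\[
M=n^{-4},\qquad V=n^{2-\epsilon},\qquad\tau=n^{-3-k},\qquad b=n^{-4+k}.
\]
Then $\sigma=n^{-1-k-\epsilon}$, $F=n^{1+k-\epsilon}$ and $MV^2=n^3\tau V^2b=n^{-2\epsilon}$. The pressure condition in \eqref{par2} reads $\gamma(8-3k)<9-k-\epsilon$. Thus \eqref{par1} and \eqref{par2} hold for small $\epsilon>0$ and large $n$. For small $\epsilon$, the second quantity in \eqref{lower} tends to infinity with $J$ if $s>1+k/(12-3k)$. As $k\to k_0$, this bound tends to $\max\{1,s(\gamma)\}$.

For the density, define $k\ge1/3$ by $3+3k=2/(\gamma-1)$, and take
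\[
M=n^{-3-\epsilon},\qquad V=n,\qquad\tau=n^{-3-k},\qquad b=\sigma=n^{-2-k}.
\]
The pressure condition reads $\gamma(3+3k-\epsilon)<5+3k-\epsilon$, which is true. The other conditions again hold for small $\epsilon>0$ and large $n$. For small $\epsilon$, the first quantity in \eqref{lower} tends to infinity if
\[
q>\frac{6+4k}{3+3k}=\gamma+\frac13.
\]
Theorem \ref{sharp} is proved.

\section{Proof of Theorem \ref{exist}}

We follow the scheme of Lions and Feireisl \cite{Li,F1,FNP}. Liu and Zhang \cite{LZ} showed, in $\R^3$, that a bound such as \eqref{mom} with $\sigma<1$ suffices for this scheme. We give the argument for a bounded domain. Fix $11/(8\gamma+2)<\sigma<\sigma'<1$. A bar denotes a weak limit, and subsequences are not relabelled.

\paragraph{Step 1. Approximation.}
Exhaust $\Omega$ by smooth domains $\Omega_n$, and put
\[
\varrho_{0n}=\mathbf 1_{\Omega_n}\min\{\varrho_0,n\},\qquad p_n(\varrho)=\varrho^\gamma(1+n^{-5}\varrho^4).
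\]
In a smooth bounded domain, the no-slip problem with such a pressure, whose growth exponent exceeds $3/2$, has a renormalized weak solution satisfying the corresponding energy inequality for all data of finite energy; see \cite{F2} and \cite[Ch.~7]{F3}. Let $(\varrho_n,\bu_n)$ be such a solution in $\Omega_n$ with data $(\varrho_{0n},\varrho_{0n}\bu_0)$, extended by zero. For $t<0$ put $(\varrho_n,\bu_n)=(\varrho_{0n},0)$, so that the continuity equation and \eqref{renorm} hold across $t=0$.

The initial energies converge to that of $(\varrho_0,\bu_0)$. Hence Condition \ref{cond} holds, uniformly for large $n$, on each subdomain compactly contained in $\Omega$. Let $\varrho$, $\bu$, $\bm$ be the weak limits of $\varrho_n$, $\bu_n$, $\bm_n=\varrho_n\bu_n$. By \eqref{dens}, $p_n(\varrho_n)$ is locally bounded in $L^{1+\epsilon}$ for some $\epsilon>0$. Its artificial part tends to zero in measure, so $p_n(\varrho_n)\rightharpoonup\overline{\varrho^\gamma}$ in $L^1_{\rm loc}$.

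Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, equals $z$ on $[0,1]$, and is constant on $[3,\infty)$. By \eqref{renorm}, $T_k(\varrho_n)\to\overline T_k$ in $C([0,T];L^2_{\rm weak})$, and thus strongly in $L^2(0,T;W^{-1,2}(\Omega))$. Therefore $T_k(\varrho_n)\bu_n\rightharpoonup\overline T_k\bu$. Since
\[
\|\varrho_n-T_k(\varrho_n)\|_{L^1}\le ck^{1-\gamma},\qquad\|(\varrho_n-T_k(\varrho_n))\bu_n\|_{L^1}\le ck^{(1-\gamma)/2},
\]
we obtain $\bm=\varrho\bu$.

By \eqref{mom}, the momentum equation and the Aubin-Lions lemma,
\begin{equation}\label{strongm}
\lambda\bm_n\to\lambda\bm\quad\text{in }L^2(0,T;H^{-\sigma'})\quad\text{for all }\lambda\in C_0^\infty(Q_T).
\end{equation}
Hence $\bm_n\otimes\bu_n\to\varrho\bu\otimes\bu$ in distributions. All fluxes are bounded in $L^2(0,T;L^1)$, so the initial data pass to the limit as well. Thus the limit solves \eqref{ns} with the pressure $\overline{\varrho^\gamma}$.

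\paragraph{Step 2. The effective viscous flux.}
Let $\nu=2\nu_1+\nu_2>0$ and $R_{ij}=\partial_i\partial_j\Delta^{-1}$. Suppose $\beta$ is bounded and compactly supported in $Q_T$, and $\partial_t\beta+\dv(\beta\bu)=h\in L^2$. Put
\[
\Phi=\nabla\Delta^{-1}\beta,\qquad W_i=u_jR_{ij}\beta-R_{ij}(u_j\beta).
\]
Calder\'on's commutator estimate \cite{Ca}, see also \cite[Ch.~5]{Li}, states that
\[
\|\nabla W\|_{L^a}\le c\|\nabla\bu\|_{L^2}\|\beta\|_{L^q},\qquad\frac1a=\frac12+\frac1q,\quad2<q<\infty.
\]
For large $q$ this bounds $W$ in $L^2(0,T;H^{\sigma'}_{\rm loc})$. Testing the momentum equation with pressure $\pi$ by $\lambda\Phi$ gives
\begin{multline}\label{test}
\int\lambda\beta(\pi-\nu\dv\bu)=2\nu_1\int\bu\cdot\big(\beta\nabla\lambda-(R\beta)\nabla\lambda\big)-\langle\lambda\bm,W+\nabla\Delta^{-1}h\rangle\\
-\int\Phi\cdot\big(\bm\,\partial_t\lambda+(\bm\otimes\bu+\pi\I-\mathbb S(\bu))\nabla\lambda+\lambda\varrho\mathbf f\big).
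\end{multline}
To justify this, replace $\Phi$ by its spatial mollification $\Phi^\eta$. Then $W_i$ is replaced by $W_i^\eta+u_j(R_{ij}\beta)^\eta-(u_jR_{ij}\beta)^\eta$. By Friedrichs' lemma, this is bounded in $L^2(0,T;W^{1,a}_{\rm loc})$, and it converges weakly to $W_i$.

Use \eqref{test} for the approximate solutions with $\beta_n=\lambda T_k(\varrho_n)$, and for the limit with $\beta=\lambda\overline T_k$. We have $\beta_n\to\beta$ in $C([0,T];L^q_{\rm weak})$ for all finite $q$. Hence $\Phi_n\to\Phi$ locally uniformly, while $\beta_n$ and $R\beta_n$ converge strongly in $L^2(0,T;H^{-1}_{\rm loc})$. It follows that $W_n\rightharpoonup W$. Also $h_n\rightharpoonup h$ in $L^2$. In view of \eqref{strongm}, the right hand sides of \eqref{test} converge, and therefore
\begin{equation}\label{flux}
\nu\big(\overline{T_k(\varrho)\dv\bu}-\overline T_k\dv\bu\big)=\overline{\varrho^\gamma T_k(\varrho)}-\overline{\varrho^\gamma}\,\overline T_k\quad\text{a.e. in }Q_T.
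\end{equation}

\paragraph{Step 3. Convergence of the density.}
We have
\[
|T_k(\varrho_n)-T_k(\varrho)|^{\gamma+1}\le(\varrho_n^\gamma-\varrho^\gamma)(T_k(\varrho_n)-T_k(\varrho)),
\]
while $\overline{\varrho^\gamma}\ge\varrho^\gamma$ and $\overline T_k\le T_k(\varrho)$. Hence the weak limit of the left hand side is bounded by the expression in \eqref{flux}. In particular, that expression is nonnegative. Integration gives
\[
\limsup_n\|T_k(\varrho_n)-T_k(\varrho)\|_{L^{\gamma+1}(Q_T)}^{\gamma+1}\le c\limsup_n\|T_k(\varrho_n)-T_k(\varrho)\|_{L^2(Q_T)}.
\]
Since $\gamma+1>2$, both sides are bounded uniformly in $k$. By interpolation with $L^1$, $\overline T_k-T_k(\varrho)\to0$ in $L^2(Q_T)$.

Next, $\partial_t\overline T_k+\dv(\overline T_k\bu)=g_k$, where $g_k$ is the weak limit of $d_{kn}\dv\bu_n$ and
\[
0\le d_{kn}=T_k(\varrho_n)-\varrho_nT_k'(\varrho_n)\le T_k(\varrho_n)\mathbf 1_{\{\varrho_n>k\}}.
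\]
As $\overline T_k$ is bounded, the DiPerna-Lions lemma \cite{DL} shows that it satisfies \eqref{renorm} with the additional source $b'(\overline T_k)g_k$. Let $b'=0$ on $[M,\infty)$. On the set $\{\overline T_k\le M\}$, the upper limit in $n$ of $\|d_{kn}\|_{L^{\gamma+1}}$ is bounded uniformly in $k$, while $\|d_{kn}\|_{L^1}\le ck^{1-\gamma}$. By interpolation, the additional source tends to zero in $L^1$ as $k\to\infty$. Thus $\varrho$ satisfies \eqref{renorm}, also across $t=0$.

Finally, put $L_k(z)=z\int_1^zT_k(s)s^{-2}ds$, so that $zL_k'-L_k=T_k$. Up to a linear function, $L_k$ is constant near infinity. It is admissible in \eqref{renorm} after an approximation near $z=0$. Integrate \eqref{renorm} for $\varrho_n$ and for $\varrho$, and use the sign of \eqref{flux}. For almost every $t$,
\[
\int_\Omega\big(\overline{L_k(\varrho)}-L_k(\varrho)\big)(t)\,dx\le\int_0^t\!\!\int_\Omega(T_k(\varrho)-\overline T_k)\dv\bu.
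\]
Let $k\to\infty$. Since $|L_k(z)-z\log z|\le\mathbf 1_{\{z>k\}}z\log z$, we obtain $\overline{\varrho\log\varrho}=\varrho\log\varrho$. Strict convexity gives $\varrho_n\to\varrho$ in measure, so $\overline{\varrho^\gamma}=\varrho^\gamma$. Inequality \eqref{energy} follows by lower semicontinuity. Theorem \ref{exist} is proved.

\appendix
\section{Appendix}

\paragraph{Proof of Lemma \ref{transport}.}
Let $\mu'=\frac12(\mu+|B_4|^{-1}\mathbf 1_{B_4})$. By Brenier's theorem \cite{Br}, there is a convex function $v$ on $B_1$ whose gradient maps the normalized Lebesgue measure on $B_1$ to $\mu'dz$. As $|\nabla v|\le4$, it extends continuously to $\overline B_1$. The function
\[
\varphi(z)=\max_{|y|\le1}\,(z\cdot y-v(y))
\]
is convex and $1$-Lipschitz on $\R^4$.

\paragraph{A family of log-concave measures.}
For $z\in\R^4$ and $\tau>0$, put
\[
V(y)=(\varphi(z)-z\cdot y+v(y))/\tau,\qquad D=\{y\in\overline B_1:V(y)\le1\}.
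\]
The function $V\ge0$ is convex and vanishes at some point $y_*$. Let $\mathsf E$ be the expectation for the probability density $e^{-V}/\mathcal Z$ on $B_1$. Let $\Sigma$ be its covariance matrix, and put $\eta=\Sigma^{-1/2}(y-y_*)$.

By convexity, $\{V\le k\}\subset y_*+k(D-y_*)$ for $k\ge1$. Hence
\begin{equation}\label{lc1}
e^{-1}|D|\le\mathcal Z\le C|D|,\qquad\mathsf E\,e^{V/2}\le C,\qquad\Sigma\le C(\operatorname{diam}D)^2\I.
\end{equation}
For any convex body and any point, a fixed fraction of the volume of the body lies at distance at least a quarter of its diameter from that point. The density is at least $1/(C|D|)$ on $D$, and $\eta$ has unit covariance. Therefore $D$ has diameter at most $C$ in the variable $\eta$, and
\begin{equation}\label{lc2}
|\eta|\le C\max\{1,V\},\qquad|D|\le C(\det\Sigma)^{1/2}.
\end{equation}

\paragraph{The exceptional set.}
Let $U_0\subset\R^4$ be the open set where the Hardy-Littlewood maximal function of the measure $\mu\,dz+\mathbf 1_{B_7}\Delta\varphi$ exceeds $N$, and let $U=U_0\cap B_2$. This measure has mass at most $C$. Hence $|U_0|\le C/N$, and $\mu\le N$ almost everywhere outside $U_0$. For large $N$ we have $d(z):=\dist(z,\R^4\setminus U_0)\le1$. A small multiple of the square of the regularized distance \cite[Ch.~VI]{St} is a function $\delta\in W^{2,\infty}(\R^4)$ with
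\[
d^2/C\le\delta\le d^2,\qquad|\nabla\delta|^2\le C\delta,\qquad|D^2\delta|\le C.
\]

Let $z\in B_3$, and let $\tau>0$ satisfy $\delta(z)\le\tau\le2$. Choose $\bar z\notin U_0$ with $|z-\bar z|=d(z)$, and $\bar y\in\partial\varphi(\bar z)$. The convex function
\[
\tilde\varphi(z')=\varphi(z')-\varphi(\bar z)-\bar y\cdot(z'-\bar z)\ge0
\]
has mean at most $CNR^2$ on $B(\bar z,R)$ for $R\le3$, by the bound on the maximal function. It is subharmonic and $2$-Lipschitz, so $\tilde\varphi(z')\le CN|z'-\bar z|^2$ everywhere. In particular, on $B(z,\sqrt\tau)$ it is at most $CN\tau$ and is $CN\sqrt\tau$-Lipschitz.

For $y\in D$ we have $\tilde\varphi(z')\ge(y-\bar y)\cdot(z'-z)-\tau$ for all $z'$. Thus $|y-\bar y|\le CN\sqrt\tau$. Conversely, suppose $z'=\nabla v(y)\in B(z,\sqrt\tau)$. Then $y\in\partial\varphi(z')$, and
\[
\tau V(y)=\varphi(z)-\varphi(z')-y\cdot(z-z')\le CN\sqrt\tau\,|z-z'|.
\]
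So $D$ contains the preimage under $\nabla v$ of $B(z,\sqrt\tau/(CN))$. Since $\mu'\ge1/C$ on this ball, $|D|\ge\tau^2/(CN^4)$. Together with \eqref{lc1}, these facts give
\begin{equation}\label{lc3}
\Sigma\le CN^2\tau\,\I,\qquad|\log(\mathcal Z/\tau^2)|\le C\log N.
\end{equation}
On $U$ define $h(z)=\I+\Sigma(z,\delta(z))/\delta(z)$. Since also $\Sigma\le\I$, assertion (a) follows.

\paragraph{Proof of (b).}
Let $z\in U\cap B_1$, $\tau=\delta(z)$ and $z'\in O(z)$. Then $|z'-z|\le c_0d(z)$, so $z'\in U$ and $\theta:=\delta(z)/\delta(z')=1+O(c_0)$. Moreover, the vector $k=\Sigma^{1/2}(z'-z)/\tau$ satisfies $|k|\le c_0$.

The probability measure belonging to $(z',\delta(z'))$ has density proportional to $\exp((1-\theta)V+\theta k\cdot\eta)$ with respect to the one belonging to $(z,\tau)$. By \eqref{lc1} and \eqref{lc2}, the covariance of $\eta$ under this measure is $\I+O(c_0)$. For small $c_0$, this proves the assertion on the variation of $g$ and $\delta$.

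If $\nabla v(y)=z'\in O(z)$, then convexity and \eqref{lc2} give
\[
V(y)\le k\cdot\eta\le Cc_0\max\{1,V(y)\}.
\]
Thus $y\in D$ for small $c_0$. Since $g\ge\Sigma/\delta^2$, we conclude that
\[
\int_{O(z)}\mu\le C|D|\le C(\det\Sigma)^{1/2}\le C\delta^4(\det g)^{1/2}.
\]

\paragraph{Proof of (c).}
Consider the smooth function
\[
\Psi(z,\tau)=\tau\log\int_{B_1}e^{(z\cdot y-v(y))/\tau}dy-2\tau\log\tau.
\]
Differentiation gives $\nabla_z\Psi=\mathsf Ey$ and $\partial_\tau\Psi=\log(\mathcal Z/\tau^2)+\mathsf EV-2$. Put $\tau=\delta(z)+1/n$ and $\Phi_n(z)=\Psi(z,\tau)$. For $\xi\in\R^4$,
\[
D^2\Phi_n\,\xi\cdot\xi=\frac1\tau\operatorname{Var}\big(\xi\cdot y+(\xi\cdot\nabla\delta)V\big)-\frac2\tau(\xi\cdot\nabla\delta)^2+\partial_\tau\Psi\,D^2\delta\,\xi\cdot\xi.
\]
By \eqref{lc1} and \eqref{lc3}, $\operatorname{Var}V\le C$ and $|\partial_\tau\Psi|\le C\log N$ in $B_3$. Hence, in $B_3$,
\[
|\nabla\Phi_n|\le C\log N,\qquad\frac\Sigma{2\tau}-C\log N\,\I\le D^2\Phi_n\le CN^2\I.
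\]
Fix $\zeta\in C_0^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. Then $\varphi_n=\zeta(\Phi_n-\Phi_n(0))$ and $h_n=\zeta(\I+\Sigma/\tau)$ satisfy (c). The lemma is proved.

\end{document}
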